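# Ax's conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of characteristic $p>0$. We prove that every subscheme of $\mathbb P^n_k$ defined by forms whose degrees sum to at most $n$ contains a geometrically irreducible $k$-subvariety. With Kollár's theorem in characteristic zero, this settles Ax's 1968 conjecture that every perfect pseudo-algebraically closed field is $C_1$. The main step is a Tsen theorem for the Fargues–Fontaine curve. It also proves Fargues' conjecture that the function field of this curve is $C_1$, provided the perfectoid base field is large enough.

## 1. Introduction

Call a system of forms $f_1,\dots,f_r$ of positive degrees $d_1,\dots,d_r$ in $N$ variables a *low-degree system* if $\sum d_i<N$. A field is $C_1'$ if every low-degree system over it has a nontrivial zero. It is $C_1$ if this holds for $r=1$.

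Finite fields are $C_1'$ by the Chevalley–Warning theorem, which Ax and Katz [Ka] sharpened to a congruence modulo a power of $q$. Esnault–Katz [EK] and Esnault–Wan [EW] lifted that congruence to a divisibility of Frobenius eigenvalues in each cohomological degree, with no hypothesis on singularities. The affine question left open in [EW] has since been answered by Wan–Zhang, and independently by Rai–Shuddhodan; see [WZ].

These results take the Ax–Katz theorem as input. The problem behind them is to find the geometry that forces it. For the exponent in the congruence, the conjectural answer is divisibility of the motive [EW, §3], which we do not address. For the existence of solutions, the conjectural answer goes back to Ax [Ax, Problem 3] and makes sense over every field. We prove it.

**Theorem A.** *Let $k$ be a field of characteristic $p>0$. Let $X\subset\mathbb P^n_k$ be defined by forms of positive degrees $d_1,\dots,d_r$, with $d:=\sum d_i\le n$. Then $X$ contains a geometrically irreducible closed $k$-subvariety of dimension at least $n-d$.*

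Nothing is assumed about the singularities or the dimension of $X$. Both bounds are sharp. The norm form of a separable extension of degree $d\le n+1$ defines a union of $d$ conjugate, independent hyperplanes, and every geometrically irreducible $k$-subvariety lies in their intersection.

A field is *pseudo-algebraically closed* (PAC) if every geometrically integral variety over it has a rational point. Theorem A and Kollár's theorem in characteristic zero give the following.

**Corollary B (Ax's conjecture).** *Every perfect PAC field is $C_1'$, and in particular $C_1$.*

By the theorems of Lang–Nagata and Greenberg [Gr], it follows that for a perfect PAC field $k$, extensions of transcendence degree $j$ are $C_{j+1}$ and $k((t))$ is $C_2$.

### Previous results

A perfect PAC field was known to be $C_1$ in four cases:

- its absolute Galois group is abelian (Ax [Ax, Theorem D]);
- it contains an algebraically closed field (Denef–Jarden–Lewis [DJL]; Starr [St] extended this to degenerations of separably rationally connected varieties);
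- it has characteristic zero (Kollár [Ko]);
- its absolute Galois group is a pro-$\ell$ group for some prime $\ell$ (Wittenberg [Wi]).

In general, perfect PAC fields were known to be $C_2$, meaning that a form of degree $d$ in more than $d^2$ variables has a nontrivial zero [DJL], [FJ, §21.3]. Over such fields, hypersurfaces of degree $d\le n$ in $\mathbb P^n$ were known to carry a zero-cycle of degree one [Wi]. Kollár's proof uses resolution of singularities, which is not known in characteristic $p$, and Kawamata–Viehweg vanishing, which is false there.

To see why point counts do not suffice, form the finite set of subvarieties of $X_{\bar k}$ obtained from the irreducible components by repeatedly taking components of intersections. Theorem A amounts to saying that the Galois group of $k$ fixes a member of this set. Chevalley–Warning and Chebotarev's theorem show only that each individual element of the Galois group fixes a member.

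### The method

An extension $F/k$ is *primary* if every element of $F$ that is separably algebraic over $k$ lies in $k$. An integral $k$-variety is geometrically irreducible if and only if its function field is primary over $k$. We deduce Theorem A from the following statement.

**Theorem C.** *Every field of characteristic $p$ has a primary extension that is $C_1'$.*

The $C_1$ fields supplied by Tsen's theorem contain $\overline{\mathbb F}_p$, so they are not even primary over $\mathbb F_p$. We use instead the function field of the Fargues–Fontaine curve [FF], in the equal characteristic form studied by Hartl and Pink [HP].

Throughout, a *base field* is an algebraically closed field $C$ of characteristic $p$, complete for a nontrivial nonarchimedean absolute value. Extensions of base fields are isometric. We write $\mathcal O_C$ and $\mathfrak m_C$ for the valuation ring and its maximal ideal.

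Call $C$ *rich* if it is spherically complete, $|C^\times|=\mathbb R_{>0}$, and its residue field is uncountable. For example, the Hahn series field $\Omega((\varpi^{\mathbb R}))$ is a rich base field whenever $\Omega$ is an uncountable algebraically closed field of characteristic $p$ [Po].

**Theorem D.** *Let $E$ be a nonarchimedean local field of characteristic $0$ or $p$, with residue field $\mathbb F_q$, and let $C\supset\mathbb F_q$ be a base field. Let $F_{E,C}$ be the function field of the associated Fargues–Fontaine curve.*

1. *Every low-degree system over $F_{E,C}$ has a nontrivial zero in $F_{E,C'}$ for some base field $C'\supset C$.*
2. *If $C$ is rich, then $F_{E,C}$ is $C_1'$.*

Fargues conjectured that the function field of the curve is $C_1$ [Fa]. Theorem D proves this for rich $C$. We do not prove it for every $C$.

The proof follows Tsen's count of unknowns and equations. The equations are now convergent series in $p$-power roots of the unknowns. Section 2 shows that the count still produces a solution after $C$ is enlarged. Section 3 applies this to $E=\mathbb F_p((z))$. Section 4 shows that the resulting field can be made primary over any purely transcendental extension of $\mathbb F_p$, and Section 5 deduces Ax's conjecture. These sections use no results about the Fargues–Fontaine curve. Section 6 treats general $E$.

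## 2. Solving equations in a perfect polydisc

Fix a base field $C$ and an integer $M\ge1$. Put
$$R=C[y_1^{1/p^\infty},\dots,y_M^{1/p^\infty}].$$
For $g\in R$, let $\|g\|$ be the largest absolute value of a coefficient of $g$. Let $R^\circ=\{g:\|g\|\le1\}$, and let $\widehat R$ be the completion of $R$.

Following Berkovich [Be], let $S$ be the set of multiplicative nonarchimedean seminorms $g\mapsto|g(s)|$ on $R$ that extend the absolute value of $C$ and satisfy
$$\max_j|y_j(s)|=1.$$
We have $|g(s)|\le\|g\|$. So $S$ is a closed subset of $\prod_{g\in R}[0,\|g\|]$, and it is compact.

For $s\in S$, let $C_s$ be a completed algebraic closure of the completed fraction field of $R/\ker s$. This is a base field containing $C$. The map $R\to C_s$ extends by continuity to $\widehat R$, and we write it as $G\mapsto G(s)$. For $G\in\widehat R$, the function $s\mapsto|G(s)|$ is a uniform limit of continuous functions, so it is continuous.

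**Lemma 2.1.** *If $g_1,\dots,g_L\in R$ have zero constant term and $L<M$, they have a common zero in $S$.*

*Proof.* Choose $a$ such that all $g_i$ lie in the polynomial ring $C[w]$, where $w_j=y_j^{1/p^a}$. A multiplicative nonarchimedean seminorm on $C[w]$ extends to $R$ by $|g|=|g^{p^b}|^{1/p^b}$ for $b\gg0$. It therefore suffices to construct the seminorm on $C[w]$.

Let $D=C[w]/(g_1,\dots,g_L)$, and let $\mathfrak n$ be the maximal ideal generated by the $w_j$. Krull's principal ideal theorem gives $\dim D_{\mathfrak n}\ge1$. Hence $\dim_C D/\mathfrak n^b\to\infty$ as $b\to\infty$.

Let $A$ be the image of $\mathcal O_C[w]$ in $D$. The image of $A$ in $D/\mathfrak n^b$ is a finitely generated torsion-free $\mathcal O_C$-module that spans $D/\mathfrak n^b$. It is thus free of rank $\dim_C D/\mathfrak n^b$. It follows that $A/\mathfrak m_CA$ has infinite dimension over $\mathcal O_C/\mathfrak m_C$. So some $w_j$ is not nilpotent in $A/\mathfrak m_CA$. Choose a prime $\mathfrak p\supset\mathfrak m_CA$ of $A$ with $w_j\notin\mathfrak p$.

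Let $\mathfrak q\subset\mathfrak p$ be a minimal prime of $A$. Its elements are zero divisors and $A$ is torsion-free over $\mathcal O_C$, so $\mathfrak q\cap\mathcal O_C=0$. Thus $K=\operatorname{Frac}(A/\mathfrak q)$ contains $C$, and there is a homomorphism $C[w]\to K$ killing the $g_i$. Choose a valuation ring $V$ of $K$ dominating $(A/\mathfrak q)_{\mathfrak p}$, with additive valuation $v$. Then $V\cap C=\mathcal O_C$. For $g\in C[w]$ put
$$|g|=\inf\{|c|:c\in C^\times,\ g/c\in V\}<\infty.$$
For $c\in C^\times$, we have $v(g)>v(c)$ if $|c|>|g|$, and $v(g)<v(c)$ if $|c|<|g|$. Since $|C^\times|$ is dense in $\mathbb R_{>0}$, these two implications show that $|\cdot|$ is multiplicative and nonarchimedean.

This seminorm extends the absolute value of $C$ and vanishes on the $g_i$. All the variables lie in $V$, and $w_j$ is a unit of $V$. So $\max_i|w_i|=1$. ∎

**Proposition 2.2.** *If $G_1,\dots,G_L\in\widehat R$ have zero constant term and $L<M$, they have a common zero in $S$.*

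*Proof.* Given $\varepsilon>0$, choose $g_i\in R$ with zero constant term and $\|G_i-g_i\|<\varepsilon$. At a common zero $s\in S$ of the $g_i$, we have $\max_i|G_i(s)|<\varepsilon$. So the continuous function $\max_i|G_i(s)|$ has infimum $0$ on the nonempty compact space $S$, and it attains this value. ∎

The next lemma lets us avoid enlarging a rich field. Call a base field *small* if it has a countable dense subset. Every countable subset of a base field lies in a small base subfield. If $C$ is small, so is each $C_s$, by continuity of roots.

**Lemma 2.3.** *Let $C$ be rich, let $C_0\subset C$ be a small base field, and let $C_1\supset C_0$ be another small base field. There is an isometric $C_0$-embedding $C_1\to C$.*

*Proof.* An isometric embedding into $C$ extends to completions and to algebraic extensions. We can therefore adjoin the elements of a countable dense subset of $C_1$ one at a time, passing to completed algebraic closures. Polynomials over $C_0$ split into linear factors. So it suffices to find, for a given $a\in C_1\setminus C_0$, an element $a'\in C$ with
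$$|a'-c|=|a-c|\qquad\text{for all }c\in C_0.$$

Put $\rho=\inf_{c\in C_0}|a-c|>0$. The discs $\{x\in C:|x-c|\le|a-c|\}$, for $c\in C_0$, are nested. By spherical completeness they have a common point $b$. The closed disc of radius $\rho$ about $b$ is a disjoint union of uncountably many open discs of radius $\rho$, and only countably many of them meet $C_0$. Choose $a'$ in one that does not. Then
$$\rho\le|a'-c|\le|a-c|\qquad\text{for all }c\in C_0.$$
This gives the required equality when $|a-c|=\rho$. Otherwise choose $c'\in C_0$ with $|a-c'|<|a-c|$. Then $|c-c'|=|a-c|>|a'-c'|$, so again $|a'-c|=|a-c|$. ∎

## 3. A Frobenius-twisted Tsen theorem

For a base field $C$, let $B_C$ be the ring of Laurent series
$$b=\sum_{i\in\mathbb Z}b_iz^i,\qquad b_i\in\mathcal O_C,$$
that converge on $0<|z|<1$. Convergence means that $|b_i|\sigma^i\to0$ as $i\to-\infty$ for every $\sigma\in(0,1)$. Each Gauss norm
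$$|b|_\sigma=\max_i|b_i|\sigma^i$$
is multiplicative, so $B_C$ is a domain. It has the ring automorphism
$$\varphi\Big(\sum b_iz^i\Big)=\sum b_i^pz^i.$$

For $e\ge1$, define the additive group
$$P_e(C)=\{b\in B_C:\varphi(b)=z^eb\}.$$
The defining condition says that $b_{i-e}=b_i^p$ for all $i$. Consequently,
$$b\in P_e(C)\ \text{ and }\ b_0=\dots=b_{e-1}=0\quad\Longrightarrow\quad b=0.\tag{3.1}$$
Moreover, any $a_0,\dots,a_{e-1}\in\mathfrak m_C$ define an element
$$\Theta_e(a_0,\dots,a_{e-1})=\sum_{j=0}^{e-1}\sum_{n\in\mathbb Z}a_j^{p^{-n}}z^{j+ne}\in P_e(C).$$
The series converges because $|a_j|^{p^{-n}}$ decays doubly exponentially as $n\to-\infty$.

Since $P_eP_{e'}\subset P_{e+e'}$, the set
$$F_C=\{b/b':\ b,b'\in P_e(C)\text{ for some }e\ge1,\ b'\ne0\}$$
is a subfield of $\operatorname{Frac}B_C$. It is fixed pointwise by $\varphi$ and is functorial in $C$. This is the field $F_{E,C}$ for $E=\mathbb F_p((z))$.

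**Theorem 3.1.** *Every low-degree system over $F_C$ has a nontrivial zero in $F_{C'}$ for some base field $C'\supset C$. If $C$ is small, $C'$ can be taken small.*

*Proof.* Let $f_1,\dots,f_r$ be the forms, in variables $X_1,\dots,X_N$. After multiplying by the product of all denominators, we may assume that every coefficient lies in $P_h(C)$ for a single $h\ge1$. Since $N>\sum d_l$, we can choose $e\ge1$ such that
$$Ne>\sum_{l=1}^r m_l,\qquad\text{where }m_l=d_le+h.\tag{3.2}$$

Apply Section 2 with $M=Ne$ and variables $y_{\nu j}$, for $1\le\nu\le N$ and $0\le j<e$. Fix a nonzero $\varpi\in\mathfrak m_C$ and put
$$\xi_{\nu,j+ne}=(\varpi y_{\nu j})^{p^{-n}}\in R^\circ\qquad(n\in\mathbb Z).\tag{3.3}$$
These elements have zero constant term, and $\|\xi_{\nu,i}\|\to0$ as $i\to-\infty$. For $s\in S$, put
$$x_\nu(s)=\sum_{i\in\mathbb Z}\xi_{\nu,i}(s)z^i=\Theta_e\big(\varpi y_{\nu0}(s),\dots,\varpi y_{\nu,e-1}(s)\big)\in P_e(C_s).$$
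The vector $x(s)$ is nonzero, because $\max|y_{\nu j}(s)|=1$. Also $f_l(x(s))\in P_{m_l}(C_s)$.

Consider a term $cX_{\nu_1}\cdots X_{\nu_d}$ of $f_l$, where $d=d_l$ and $c=\sum c_iz^i$. The coefficient of $z^m$ in $c\,x_{\nu_1}(s)\cdots x_{\nu_d}(s)$ is the value at $s$ of
$$\sum_{i_0+\dots+i_d=m}c_{i_0}\,\xi_{\nu_1,i_1}\cdots\xi_{\nu_d,i_d}.\tag{3.4}$$
This series converges in $\widehat R$. Indeed, every factor has norm at most $1$, and its norm tends to $0$ as its index tends to $-\infty$. For each $T$, only finitely many tuples with sum $m$ have all entries at least $-T$. Since $d\ge1$, the sum (3.4) has zero constant term.

Adding over the terms of $f_l$, we obtain elements $G_{l,m}\in\widehat R$ with zero constant term such that
$$f_l(x(s))=\sum_{m\in\mathbb Z}G_{l,m}(s)z^m\qquad\text{for all }s\in S.$$
By (3.2), there are fewer than $M$ pairs $(l,m)$ with $0\le m<m_l$. Proposition 2.2 gives a point $s\in S$ at which all the corresponding $G_{l,m}$ vanish. By (3.1), $f_l(x(s))=0$ for every $l$.

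Dividing $x(s)$ by a nonzero coordinate gives a nontrivial zero in $F_{C_s}$. Take $C'=C_s$. ∎

**Corollary 3.2.** *If $C$ is rich, then $F_C$ is $C_1'$.*

*Proof.* A low-degree system over $F_C$ involves only countably many elements of $C$. It is therefore defined over $F_{C_0}$ for a small base field $C_0\subset C$. By Theorem 3.1 it has a nontrivial zero in $F_{C_1}$ for some small $C_1\supset C_0$. Lemma 2.3 gives an embedding $F_{C_1}\to F_C$ over $F_{C_0}$. ∎

## 4. A primary embedding into $F_C$

Let $I$ be any set and let $\kappa=\overline{\mathbb F}_p$. Choose an uncountable algebraically closed field $\Omega\supset\kappa$ containing a family $(\alpha_i,\beta_i)_{i\in I}$ of elements that are algebraically independent over $\kappa$. Let $u$ be an indeterminate, and put
$$\ell_i=\alpha_i+\beta_iu\in\Omega(u).$$
We abbreviate these families by $\alpha$, $\beta$ and $\ell$. The following lemma is a form of Bertini's irreducibility theorem for a generic line.

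**Lemma 4.1.** *The $\ell_i$ are algebraically independent over $\kappa$, and $\Omega(u)$ is primary over $\kappa(\ell)$.*

*Proof.* Let $\kappa'$ be the algebraic closure of $\kappa(\alpha)$ in $\Omega$. Since $\beta_i=(\ell_i-\alpha_i)/u$, we have $\kappa'(\beta,u)=\kappa'(\ell,u)$, and the $\ell_i$ together with $u$ are algebraically independent over $\kappa'$. As $\kappa$ is algebraically closed, it follows that $\kappa(\ell)$ is algebraically closed in $\kappa'(\beta,u)$.

Let $w\in\Omega(u)$ be separably algebraic over $\kappa(\ell)$, with monic minimal polynomial $Q$. Every element of $\kappa(\ell)$ expands as a power series in $u$ over $\kappa(\alpha,\beta)$. Taking the constant term is the isomorphism $\kappa(\ell)\to\kappa(\alpha)$ given by $\ell_i\mapsto\alpha_i$. So $Q$ modulo $u$ is separable and splits over $\kappa'$. By Hensel's lemma, $Q$ splits over $\kappa'(\beta)[[u]]$. Thus, inside $\Omega((u))$,
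$$w\in\Omega(u)\cap\kappa'(\beta)[[u]].$$

A power series that is rational over an extension of its coefficient field is rational over that field. Indeed, a relation $A(u)w=A'(u)$ with bounded degrees is a linear system in the coefficients of $A$ and $A'$. Hence $w\in\kappa'(\beta,u)$, and the first paragraph gives $w\in\kappa(\ell)$. ∎

Now take the rich base field $C=\Omega((\varpi^{\mathbb R}))$, and let $\mathcal K=\operatorname{Frac}B_C$. Put
$$\sigma=|\varpi|^{2(p-1)},\qquad u=\varpi^{-2(p-1)}z.$$
The norm $|\cdot|_\sigma$ is the largest absolute value of a coefficient in the expansion in powers of $u$. It extends to an absolute value on $\mathcal K$. Every nonzero element of $B_C$, once scaled by an element of $C^\times$ to have norm $1$, reduces to a nonzero Laurent polynomial in $u$. So the residue field of $\mathcal K$ is $\Omega(u)$.

**Lemma 4.2.** *For all $a,b\in\Omega$, some element of $F_C$ has norm at most $1$ and residue $a+bu$.*

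*Proof.* Put
$$\theta(a,b)=\Theta_2(a\varpi^{3p+1},\,b\varpi^{p+3})\in P_2(C).$$
For $\gamma>0$ and $n\in\mathbb Z$, write $h_\gamma(n)=\gamma p^{-n}+4(p-1)n$. Substituting $z=\varpi^{2(p-1)}u$ gives
$$\theta(a,b)=\sum_{n\in\mathbb Z}a^{p^{-n}}\varpi^{h_{3p+1}(n)}u^{2n}+\sum_{n\in\mathbb Z}b^{p^{-n}}\varpi^{h_{p+3}(n)+2(p-1)}u^{2n+1}.$$
The function $h_\gamma$ is convex, and
$$h_\gamma(1)-h_\gamma(0)=(p-1)(4-\gamma/p),\qquad h_\gamma(-1)-h_\gamma(0)=(p-1)(\gamma-4).$$
So for $4<\gamma<4p$, its minimum on $\mathbb Z$ is attained only at $n=0$. Both $3p+1$ and $p+3$ lie in this interval for every prime $p$.

At $n=0$, the exponent of $\varpi$ equals $3p+1$ in both sums. Therefore
$$\big|\varpi^{-(3p+1)}\theta(a,b)-(a+bu)\big|_\sigma<1.$$
The element $\theta(a,b)/\theta(1,0)\in F_C$ has the required properties. ∎

**Proposition 4.3.** *There are algebraically independent elements $\tau_i\in F_C$, for $i\in I$, such that $F_C$ is primary over $\mathbb F_p(\tau)$.*

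*Proof.* By Lemma 4.2, choose $\tau_i\in F_C$ with residue $\ell_i$. The $\ell_i$ are algebraically independent over $\kappa$, so every nonzero polynomial over $\kappa$, evaluated at the $\tau_i$, has norm $1$. Hence the $\tau_i$ are algebraically independent over $\kappa$, and $|\cdot|_\sigma$ is trivial on $\kappa(\tau)\subset\mathcal K$.

Let $w\in F_C$ be separably algebraic over $\mathbb F_p(\tau)$. The absolute value remains trivial on the algebraic extension $\kappa(\tau,w)$. Reduction therefore embeds $\kappa(\tau,w)$ in $\Omega(u)$, carrying $\kappa(\tau)$ onto $\kappa(\ell)$. By Lemma 4.1, $w\in\kappa(\tau)$.

The automorphism $\varphi$ of $\mathcal K$ fixes $w$ and every $\tau_i$, and it acts on $\kappa$ by $c\mapsto c^p$. Write $w$ as a reduced fraction of polynomials in the $\tau_i$ over $\kappa$, with a chosen nonzero coefficient of the denominator normalized to $1$. By uniqueness of this expression, every coefficient satisfies $c^p=c$. So $w\in\mathbb F_p(\tau)$. ∎

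## 5. Proof of Ax's conjecture

**Proof of Theorem C.** Let $k$ have characteristic $p$. Choose a transcendence basis $(t_i)_{i\in I}$ of $k/\mathbb F_p$, and put $k_0=\mathbb F_p(t_i:i\in I)$. By Proposition 4.3 and Corollary 3.2, $k_0$ has a primary extension $F$ that is $C_1'$. Extend the inclusion $k_0\subset F$ to an embedding $\bar k\subset\bar F$, and let $F'=kF$.

The field $F'$ is algebraic over $F$. So a low-degree system over $F'$ is defined over a finite subextension, say of degree $\delta$ over $F$. Expanding in a basis gives a system over $F$ in $\delta N$ variables whose degrees sum to at most $\delta\sum d_i$. This system has a nontrivial zero. Hence $F'$ is $C_1'$.

Since $F/k_0$ is primary, the restriction map
$$\operatorname{Aut}(\bar F/F)\to\operatorname{Aut}(\bar k/k_0)$$
is surjective. Every element of $\operatorname{Aut}(\bar k/k)$ therefore extends to an automorphism of $\bar F$ fixing both $F$ and $k$, and hence $F'$. An element of $F'$ that is separably algebraic over $k$ is thus fixed by $\operatorname{Aut}(\bar k/k)$, so it lies in $k$. Hence $F'/k$ is primary. ∎

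**Proof of Theorem A.** Adjoin indeterminates $c_{j\nu}$ to $k$, for $1\le j\le n-d$ and $0\le\nu\le n$, and call the resulting field $k'$. The equations of $X$, together with the $n-d$ linear forms $\sum_\nu c_{j\nu}X_\nu$, have total degree $n$ in $n+1$ variables. By Theorem C they have a nontrivial zero in a primary extension $F'$ of $k'$. Since $k'/k$ is purely transcendental, $F'/k$ is also primary.

Let $Z$ be the reduced closure of the image of the resulting map $\operatorname{Spec}F'\to X$. Its function field embeds in $F'$, so it is primary over $k$. Thus $Z$ is geometrically irreducible. Moreover, $Z_{k'}$ meets the generic linear subspace of codimension $n-d$. So $\dim Z\ge n-d$. ∎

**Proof of Corollary B.** In characteristic zero, PAC fields are $C_1'$ by [Ko, Theorem 2]. Let $k$ be a perfect PAC field of characteristic $p$. By Theorem A, the zero locus of a low-degree system contains a reduced, geometrically irreducible subvariety $Z$. Since $k$ is perfect, $Z$ is geometrically integral. Since $k$ is PAC, $Z$ has a $k$-point. ∎

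## 6. The Fargues–Fontaine curve over any local field

We now prove Theorem D. In mixed characteristic the coefficient formula (3.4) is not available. We replace the vanishing of coefficients by an inequality between Gauss norms, which survives passage to the limit.

We recall the definitions from [FF]. Let $\pi$ be a uniformizer of $E$. For a perfect $\mathbb F_q$-algebra $A$, let $W(A)$ be the ring of $\mathcal O_E$-Witt vectors; it is $A[[\pi]]$ if $E$ has characteristic $p$. Each element of $W(A)[1/\pi]$ has a unique expansion $\sum_{i\gg-\infty}[b_i]\pi^i$, and this expansion is functorial in $A$. The Frobenius $\varphi$ replaces each $b_i$ by $b_i^q$.

For $\sigma\in(0,1)$, the formula
$$\Big|\sum[b_i]\pi^i\Big|_\sigma=\max_i|b_i|\sigma^i$$
defines a multiplicative norm on $W(\mathcal O_C)[1/\pi]$. Let $B_C^+$ be the completion for this family of norms. The norms and $\varphi$ extend to $B_C^+$, and $|\varphi(b)|_{\sigma^q}=|b|_\sigma^q$. In this section put
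$$P_e(C)=(B_C^+)^{\varphi=\pi^e}.$$
The curve is $\operatorname{Proj}\bigoplus_{e\ge0}P_e(C)$. Its function field $F_{E,C}$ consists of the ratios of elements of equal degree.

For $m\ge1$, say that $b\in B_C^+$ has an *$m$-gap* if
$$|b|_\sigma\le\max\Big\{\frac{\sigma_1}{\sigma}|b|_{\sigma_1},\ \Big(\frac{\sigma}{\sigma_2}\Big)^m|b|_{\sigma_2}\Big\}\qquad\text{whenever }0<\sigma_1<\sigma<\sigma_2<1.\tag{6.1}$$

**Lemma 6.1.**

(a) *If $b=\sum[b_i]\pi^i\in W(\mathcal O_C)[1/\pi]$ and $b_0=\dots=b_{m-1}=0$, then $b$ has an $m$-gap.*

(b) *If $b\in P_m(C)$ has an $m$-gap, then $b=0$.*

*Proof.* (a) For $i\le-1$ we have $|b_i|\sigma^i\le(\sigma_1/\sigma)|b|_{\sigma_1}$. For $i\ge m$ we have $|b_i|\sigma^i\le(\sigma/\sigma_2)^m|b|_{\sigma_2}$.

(b) Suppose $b\ne0$, and put $\psi(\rho)=-\log|b|_{\exp(-\rho)}$ for $\rho>0$. This function is finite. It is concave, being a pointwise limit of infima of affine functions. The relation $\varphi(b)=\pi^mb$ gives
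$$\psi(q\rho)=q\psi(\rho)-mq\rho.$$
A concave function is differentiable somewhere. At such a point, $\psi'(q^n\rho)=\psi'(\rho)-nm$ for all $n\in\mathbb Z$. So we can choose $\rho$ with $0\le\psi'(\rho)<m$. For small $\varepsilon>0$,
$$\psi(\rho+\varepsilon)+\varepsilon>\psi(\rho),\qquad\psi(\rho-\varepsilon)+m\varepsilon>\psi(\rho).$$
This contradicts (6.1) for $\sigma=\exp(-\rho)$, $\sigma_1=\exp(-\rho-\varepsilon)$ and $\sigma_2=\exp(-\rho+\varepsilon)$. ∎

**Proof of Theorem D.** As in Theorem 3.1, assume that all coefficients of the $f_l$ lie in $P_h(C)$, and choose $e$ and $m_l$ satisfying (3.2). Define $\xi_{\nu,i}\in R^\circ$ by (3.3), with $q$ in place of $p$. For $s\in S$ put
$$x_\nu(s)=\sum_{i\in\mathbb Z}[\xi_{\nu,i}(s)]\pi^i\in P_e(C_s),\qquad b_l(s)=f_l(x(s))\in P_{m_l}(C_s).$$
We have $|x_\nu(s)|_\sigma=\max_i|\xi_{\nu,i}(s)|\sigma^i$, so $x(s)\ne0$.

*Approximate equations.* For $T\ge1$, put
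$$x_\nu^T=\sum_{i\ge-T}[\xi_{\nu,i}]\pi^i\in W(R^\circ)[1/\pi].$$
Choose forms $f_l^T$ of degree $d_l$ over $W(\mathcal O_C)[1/\pi]$ whose coefficients converge in $B_C^+$ to those of $f_l$ as $T\to\infty$. Write
$$b_l^T=f_l^T(x^T)=\sum_i[g^T_{l,i}]\pi^i,\qquad g^T_{l,i}\in R^\circ.$$
The constant term homomorphism $R^\circ\to\mathcal O_C$ sends $x^T$ to zero, and hence sends $b_l^T$ to zero. So every $g^T_{l,i}$ has zero constant term.

By (3.2) and Lemma 2.1, there is a point $s_T\in S$ with $g^T_{l,i}(s_T)=0$ for all $l$ and all $0\le i<m_l$. By Lemma 6.1(a), $b_l^T(s_T)$ has an $m_l$-gap.

*Passage to the limit.* Fix $\sigma$. The function
$$s\longmapsto|b_l^T(s)|_\sigma=\max_i|g^T_{l,i}(s)|\sigma^i$$
is continuous on $S$, since the $i$-th term is at most $\sigma^i$ and vanishes for $i\ll0$. The norms $|x_\nu(s)|_\sigma$ are bounded independently of $s$, and
$$|x_\nu(s)-x_\nu^T(s)|_\sigma\le\max_{i<-T}\|\xi_{\nu,i}\|\sigma^i\longrightarrow0.$$
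Hence $|b_l^T(s)|_\sigma$ converges to $|b_l(s)|_\sigma$ uniformly on $S$.

Let $s$ be a cluster point of $(s_T)$ in the compact space $S$. Fix $l$ and a triple $\sigma_1<\sigma<\sigma_2$. The left side minus the right side of (6.1), for $b_l^T$ and $m=m_l$, is a continuous function on $S$ that is at most $0$ at $s_T$. These functions converge uniformly to the corresponding function for $b_l$, which is therefore at most $0$ at $s$.

Thus $b_l(s)$ has an $m_l$-gap, and Lemma 6.1(b) gives $b_l(s)=0$ for every $l$. Dividing $x(s)$ by a nonzero coordinate proves (1), with $C'=C_s$. This field is small if $C$ is small.

For (2), each element of $B_C^+$ is the limit of a sequence in $W(\mathcal O_C)[1/\pi]$, so it involves only countably many elements of $C$. A given system is therefore defined over $F_{E,C_0}$ for a small base field $C_0\subset C$. Apply (1) over $C_0$, and embed the resulting small field into $C$ by Lemma 2.3. ∎
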